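\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\im}{\operatorname{Im}}

\title[Curvatures of difference equations]
{The Grothendieck--Katz principle for difference equations on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of the Grothendieck--Katz conjecture for linear difference
equations over any complex family of curves with a self-map of infinite order whose
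periodic points are Zariski dense. An equation has a full set of rational solutions
if and only if the product of its matrix along almost every periodic orbit is the
identity, and in general these products generate the Galois group. The case of
$q$-difference equations is due to Di Vizio and Hardouin \cite{DH}. The new cases are
translations of elliptic curves, and all self-maps of degree at least two, including
Mahler operators. For the latter we prove a stronger density theorem of Chebotarev type.
\end{abstract}

\maketitle

\section*{Introduction}

Grothendieck's conjecture predicts that a linear differential equation has a full set
of algebraic solutions if almost all of its $p$-curvatures vanish. Katz \cite{Ka} (1982)
showed that it is equivalent to a description of the Lie algebra of the Galois group by
$p$-curvatures. For a difference equation $Y(\varphi(x))=A(x)Y(x)$, the role of the
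$p$-curvatures is played by the products
\[ A(\varphi^{n-1}(x))\cdots A(\varphi(x))\,A(x) \]
at points $x$ of period $n$. Di Vizio \cite{D} (2002) proved the analogue of the conjecture
for $\varphi(x)=qx$ with $q$ algebraic, where periodic points arise by reduction at primes.
Di Vizio and Hardouin \cite{DH} (2022) proved it for transcendental $q$, where they arise by
specializing $q$ to roots of unity. For the shift $\varphi(x)=x+1$ the analogue is false;
see van der Put and Singer \cite[Chapter 5]{PS} (1997).

At a root of unity where its curvature is trivial, a $q$-difference equation specializes to an
\emph{iterative} $q$-difference module in the sense of Hardouin \cite{H} (2010). Masuoka and
Yanagawa \cite{MY} (2013) placed these modules in the Picard-Vessiot theory of Amano and
Masuoka \cite{AM} (2005), showing that in characteristic zero they are given by a derivation
together with a commuting automorphism of finite order. This description makes no reference to the
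multiplicative group, and the same structure appears when a translation of an elliptic curve
becomes torsion; see Remark \ref{rem:iterative}. One is thus led to ask for which difference
operators the Galois group can be recovered from such periodic specializations.

We answer this for curves in characteristic zero: it can be recovered whenever the periodic
points are Zariski dense (Theorems \ref{thm:Grothendieck} and \ref{thm:Katz}). Apart from
$q$-dilations, there are two such classes of operators, and as far as we know the result is new
for both. The first consists of translations of elliptic curves by a varying step; these occur,
for example, in the study of walks in the quarter plane \cite{DHRS} (2018). The second consists
of all self-maps of degree at least two. For them we prove that the conjugacy classes of the
curvatures are even Zariski dense in the Galois group (Theorem \ref{thm:Chebotarev}), so that a
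semisimple equation is determined by the traces of its curvatures. The differential counterpart
of this is false, since Gauss--Manin connections have nilpotent $p$-curvatures. For Mahler
equations the closest earlier results are those of Roques \cite{Ro} (2017), on equations having
algebraic solutions modulo almost all primes, and of Poulet \cite{Po} (2023), who finds
generators of the Galois group in the regular singular case. We impose no condition on the
singularities.

The proofs in \cite{D, DH} apply a rationality criterion to solutions expanded at the fixed
point $x=0$. A translation has no fixed point, so we need another method. We show that the
small divisors of the equation cancel on a strip, and obtain a solution which is holomorphic
in the step; E.~E.~Levi's extension theorem then makes it global. The device of moving the step
off the real axis goes back to Arnold \cite{Ar} (1961). In degree at least two, Theorem
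\ref{thm:Grothendieck} is an algebraic counterpart of Liv\v{s}ic's theorem, whose matrix
version for H\"{o}lder cocycles is due to Kalinin \cite{Kal} (2011). Our matrices may have poles on
the Julia set, and the solution has to be rational. We borrow the use of homoclinic orbits
from Parry \cite{Pa} (1999), Ji and Xie \cite{JX} (2023), and Ceki\'{c} and Lefeuvre \cite{CL} (2025).

Section \ref{sec:review} collects what we need from Picard-Vessiot theory, and Section
\ref{sec:curvatures} states the theorems. Section \ref{sec:translation} treats translations,
and Section \ref{sec:homoclinic} treats maps of higher degree. Section \ref{sec:conclusion}
completes the proofs and shows that the theorems fail for families of surfaces. It also deduces
a version modulo primes, in which one case is left open: translation by an algebraic point of an
elliptic curve over a number field. We prove nothing about Grothendieck's original conjecture.

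\section{Quick review on Galois groups of difference equations}\label{sec:review}

Let $K$ be a field of characteristic zero with an endomorphism $\sigma$. We assume that the
field of constants $\Bbbk=K^{\sigma}$ is algebraically closed in $K$. Given $A\in\GL_r(K)$,
consider the equation
\begin{equation}\label{equation}
\sigma(Y)=AY.
\end{equation}
We call it \emph{trivial} if it has a solution in $\GL_r(K)$. Set
\[ A_0=1,\qquad A_n=\sigma^{n-1}(A)\cdots\sigma(A)\,A,\quad n\ge 1. \]

A \emph{Picard-Vessiot ring} for \eqref{equation} is a $K$-algebra $R=K[Y,1/\det Y]$ with an
extension of $\sigma$ satisfying \eqref{equation}, such that $R^{\sigma}=\Bbbk$ and $R$ is
\emph{simple}, i.e., has no non-zero proper ideal $I$ with $\sigma(I)\subset I$. We use the
following standard facts; see \cite[Chapter 1]{PS} or \cite{AM} for bijective $\sigma$, and
\cite{W} in general.
\begin{itemize}
\item[(P1)] $R$ exists if $\Bbbk$ is algebraically closed, and hence always after a finite
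extension of $\Bbbk$.
\item[(P2)]\end{itemize}
\vspace{-\baselineskip}\vspace{-\topsep}
\begin{itemize}
\item[] The Galois group $G$ is a closed subgroup of $\GL_{r,\Bbbk}$, acting by
$g(Y)=Yg$, and $\mathcal{P}=\operatorname{Spec}R\subset\GL_{r,K}$ is a $G$-torsor over $K$.
In particular $R^G=K$.
\item[(P3)] For a commutative $\Bbbk$-algebra $T$, every ideal of $R\otimes_{\Bbbk}T$ stable under
$\sigma\otimes\mathrm{id}$ is generated by an ideal of $T$. This applies also to $R=K$.
\end{itemize}

\begin{lemma}\label{lem:constants}
Let $\Bbbk'/\Bbbk$ be a field extension. If \eqref{equation} is trivial over the fraction field of
$K\otimes_{\Bbbk}\Bbbk'$, then it is trivial over $K$.
\end{lemma}

\begin{proof}
Let $Y$ be an invertible solution. The elements $b\in K\otimes_{\Bbbk}\Bbbk'$ such that $bY$ has entries in
$K\otimes_{\Bbbk}\Bbbk'$ form a non-zero ideal. It is $\sigma$-stable since
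$\sigma(b)Y=A^{-1}\sigma(bY)$, and so it contains $1$ by (P3). Expand $Y$ along a $\Bbbk$-basis of
$\Bbbk'$. The columns of the coefficient matrices are solutions in $K^r$, and they span $K^r$.
\end{proof}

\section{Curvatures and the main theorems}\label{sec:curvatures}

\subsection{}\label{subsec:setting}
Let $S$ be an irreducible complex variety, possibly a point. Let $X\to S$ be a smooth projective
family of connected curves, and let $\varphi:X\to X$ be an $S$-morphism of infinite order which is
non-constant on the fibers. Set $K=\C(X)$ and $\sigma=\varphi^*$; the field of constants is
$\Bbbk=\C(S)$. Fix $A\in\GL_r(K)$.

The letter $U$ always denotes a non-empty Zariski open subset of $X$ on which $A$ and $A^{-1}$ are
regular. A point of $X(\C)$ is \emph{$U$-periodic} if it is periodic and its whole orbit lies in $U$.

\begin{definition}
The \emph{curvature} at a $U$-periodic point $x$ of exact period $n$ is $A_n(x)\in\GL_r(\C)$.
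An assertion holds for \emph{almost all} periodic points if, for some $U$, it holds for all
$U$-periodic points.
\end{definition}

\begin{theorem}[\textbf{Triviality}]\label{thm:Grothendieck}
Assume that the periodic points of $\varphi$ are Zariski dense in $X$. Then \eqref{equation} is
trivial if and only if its curvature equals $1$ at almost all periodic points.
\end{theorem}

By (P1) we may assume that $R$ exists, after replacing $S$ with a finite cover of an open subset.
Let $\mathbf{G}\subset\GL_{r,K}$ be the stabilizer of $\mathcal{P}$ under left multiplication, so that
$\mathbf{G}_R=YG_RY^{-1}$. This is the \emph{intrinsic Galois group} considered in \cite{Ka, DH}.
For $U$ small enough, $\mathcal{P}$ extends to a torsor over $U$, closed in $U\times\GL_r$, and
\begin{equation}\label{invariance}
A(x)\,\mathcal{P}_x=\mathcal{P}_{\varphi(x)}\quad\text{whenever}\ x,\varphi(x)\in U.
\end{equation}
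We say that a closed subgroup $\mathbf{H}\subset\GL_{r,K}$ \emph{contains the curvatures} if, once it is
extended over an open subset of $X$, the curvature at $x$ lies in $\mathbf{H}_x$ for almost all periodic $x$.
By \eqref{invariance}, $\mathbf{G}$ has this property.

\begin{theorem}[\textbf{Generation}]\label{thm:Katz}
Assume that the periodic points of $\varphi$ are Zariski dense in $X$. Then $\mathbf{G}$ is the smallest
closed subgroup of $\GL_{r,K}$ that contains the curvatures.
\end{theorem}

Suppose that $S$ is a point. For a $U$-periodic point $x$ of exact period $n$, the elements
$y^{-1}A_n(x)y$, $y\in\mathcal{P}_x$, form a conjugacy class of $G$. We call it the
\emph{curvature class} of $x$.

\begin{theorem}[\textbf{Density}]\label{thm:Chebotarev}
Assume that $S$ is a point and $\deg\varphi\ge2$. For every $U$ as above, the union of the curvature
classes of the $U$-periodic points is Zariski dense in $G$.
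\end{theorem}

An equation is \emph{semisimple} if $G$ acts completely reducibly on $\C^r$.

\begin{corollary}\label{cor:traces}
Under the assumptions of Theorem \ref{thm:Chebotarev}, let $A$, $A'$ define semisimple equations
whose curvatures have equal traces at all but finitely many periodic points. Then
$A'=\sigma(T)AT^{-1}$ for some $T\in\GL_r(K)$.
\end{corollary}

\begin{proof}
Apply the theorem to $A\oplus A'$, with a solution matrix $Y\oplus Y'$. The Galois group acts on $Y$ and $Y'$
through completely reducible representations with the same character. If $b$ is an isomorphism
between them, then $T=Y'bY^{-1}$ is Galois invariant, and it has the desired property.
\end{proof}

For the Mahler operator $\varphi(x)=x^d$, the relevant points are the roots of unity of order prime to $d$.

\begin{remark}\label{rem:iterative}
Let $S$ be a curve, and suppose that $\varphi$ has order $N$ on the fiber $X_s$. Suppose that near this
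fiber $\varphi^N$ is $x\mapsto x+t$, where $x$ is a logarithmic coordinate on $\mathbb{G}_m$ or on an
elliptic curve, and $t$ is a local parameter at $s$. If the curvature is $1$ on $X_s$, then the operator
$\Phi=A^{-1}\sigma$ satisfies $\Phi^N\equiv\mathrm{id}$ modulo $t$, and $t^{-1}(\Phi^N-\mathrm{id})$
reduces to a connection commuting with $\Phi$. We obtain a module over $\C(X_s)\#D$, where
$D=\C[\partial]\otimes\C[\Z/N\Z]$ with $\partial$ primitive. For $\mathbb{G}_m$ these are the iterative
$q$-difference modules, by \cite[Proposition 4.5]{MY}.
\end{remark}

\subsection{}\label{subsec:cases}
The ``only if'' part of Theorem \ref{thm:Grothendieck} is clear from $A_n=\sigma^n(Y)Y^{-1}$. For the
``if'' part, Lemma \ref{lem:constants} allows us to replace $S$ with a finite cover of an open subset.
Since $\varphi$ has infinite order, the fibers have genus $0$ or $1$.

Suppose $\deg\varphi=1$. In genus $0$ we may assume $\varphi(x)=x+1$ or $\varphi(x)=qx$, and density of
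the periodic points excludes the shift as well as constant $q$. In genus $1$, an automorphism
which is not a translation has finite order. Three cases therefore remain:
\begin{itemize}
\item[(i)] $X=\mathbb{P}^1\times S$ and $\varphi(x)=qx$, where $q\in\Bbbk\setminus\C$;
\item[(ii)] $X\to S$ is an elliptic scheme, and $\varphi$ is the translation by a non-torsion section
$\xi$ which takes torsion values on a Zariski dense subset of $S$;
\item[(iii)] $\deg\varphi\ge2$.
\end{itemize}
Case (i) is covered by the next result. To apply it, complete $q$ to a transcendence basis of $\Bbbk/\C$, and
let $F$ be generated over $\C$ by the other members of the basis.

\begin{theorem}[Di Vizio and Hardouin \cite{DH}]\label{thm:DH}
Let $q$ be transcendental over a field $F$ of characteristic zero, let $\Bbbk/F(q)$ be finite, and let
$K=\Bbbk(x)$, $\sigma(x)=qx$. Suppose that at all but finitely many places of $\Bbbk/F$ where $q$
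reduces to a root of unity, of order $n$ say, $A_n$ reduces to $1$. Then \eqref{equation} is trivial.
\end{theorem}

For the other cases, choose a countable algebraically closed field $F_0\subset\C$ over which all data
are defined. Call $s\in S(\C)$ \emph{generic} if it lies on no proper subvariety defined over $F_0$. Then
$\C(X_s)$ is the fraction field of $F_0(X)\otimes_{F_0(S)}\C$. By Lemma \ref{lem:constants},
\emph{it suffices to prove that the equation is trivial on $X_s$ for one generic $s$}.

\section{Translations by a varying step}\label{sec:translation}

\subsection{}\label{subsec:small_divisors}
Set $\Omega_h=\{x\in\C\mid|\im x|<h\}$ and $\Delta_\rho=\{t\in\C\mid|t|<\rho\}$. In this subsection all
functions of $x$ have period $1$. For a matrix function $B(x,t)$ we write
\[ B_n(x,t)=B(x+(n-1)t,t)\cdots B(x+t,t)\,B(x,t). \]

\begin{proposition}\label{prop:local}
Let $B$ be a holomorphic $\GL_r(\C)$-valued function on some $\Omega_h\times\Delta_\rho$. Assume
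\begin{equation}\label{vanishing}
B_n(x,a/n)=1\quad\text{for all integers}\ n\ge1\ \text{and}\ a\ \text{with}\ a/n\in\Delta_\rho.
\end{equation}
Then, after decreasing $h$ and $\rho$, there is a holomorphic $Y:\Omega_h\times\Delta_\rho\to\GL_r(\C)$ such that
\begin{equation}\label{local_equation}
Y(x+t,t)=B(x,t)\,Y(x,t).
\end{equation}
\end{proposition}

For $F=\sum_n\widehat{F}_ne^{2\pi inx}$ we use the Banach algebra norm
$\|F\|_h=\sum_n|\widehat{F}_n|e^{2\pi|n|h}$. It is invariant under real translations, and
\begin{equation}\label{Cauchy}
\|F'\|_{h-\delta}\le\delta^{-1}\|F-1\|_h,\qquad \|F(\cdot+t)\|_h\le\|F\|_{h+|\im t|}.
\end{equation}

We begin with a normalization. By \eqref{vanishing}, $B=1+t\,b(x)+O(t^2)$. Let $Y_0$ be an invertible
solution of $Y_0'=bY_0$ on the strip. By the convergence of Euler's scheme, $B_n(x,1/n)$ tends to
$Y_0(x+1)Y_0(x)^{-1}$, so $Y_0$ does have period $1$. Replacing $B$ with $Y_0(x+t)^{-1}B(x,t)Y_0(x)$
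preserves \eqref{vanishing} and gives $B=1+O(t^2)$. We can therefore fix $h>0$ with the following
property: for any $\epsilon>0$ there is $0<\rho<\min(h,1/4)$ such that \eqref{vanishing} holds on
$\Delta_{2\rho}$ and
\begin{equation}\label{small}
\|\partial_tB(\cdot,t)\|_{4h}\le\epsilon,\quad t\in\Delta_{2\rho}.
\end{equation}
Below, $c_1,c_2,c_3$ depend only on $h$, and $\epsilon$ is taken small in terms of $h$. The first lemma gives
solutions at rational steps, with a bound independent of the denominator.

\begin{lemma}\label{lem:rational}
For each $t\in\Q\cap\Delta_\rho$ there is $Z(x)$ with $\|Z-1\|_{3h}\le c_1\epsilon$ and
$Z(x+t)B(x,t)=Z(x)$.
\end{lemma}

\begin{proof}
Let $0=t_0,t_1,\dots,t_m=t$ be the convergents of the continued fraction of $|t|$, taken with the sign
of $t$, and let $q_k$ be the denominator of $t_k$. Then
\[ |t_k|<2\rho,\qquad|t_{k+1}-t_k|=\frac{1}{q_kq_{k+1}},\qquad q_k\ge2^{k/2}. \]
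Put $\delta_k=2^{-k/4}h/10$, $h_0=4h$ and $h_{k+1}=h_k-\delta_k$, so that $h_k>3h$. Starting from $Z_0=1$,
we construct $Z_k$ with $Z_k(x+t_k)B(x,t_k)=Z_k(x)$ and $e_k:=\|Z_k-1\|_{h_k}\le1/2$.

Given $Z_k$, define $F$ by $Z_k(x+t_{k+1})B(x,t_{k+1})=(1+F(x))Z_k(x)$. Subtract the equation for $Z_k$,
and use \eqref{Cauchy} and \eqref{small}. This gives
\[ q_{k+1}\|F\|_{h_{k+1}}\le\eta_k:=\frac{4}{q_k}\Big(\frac{e_k}{\delta_k}+\epsilon\Big). \]
Form the products $(1+F)_j$ with step $t_{k+1}$, and let $T$ be their average over $0\le j<q_{k+1}$.
By \eqref{vanishing} we have $(1+F)_{q_{k+1}}=1$, whence $T(x+t_{k+1})(1+F(x))=T(x)$. Thus $Z_{k+1}=TZ_k$
satisfies the required equation. If $\eta_k\le1$, then $\|T-1\|_{h_{k+1}}\le e^{\eta_k}-1\le2\eta_k$, and so
\[ e_{k+1}\le e_k+4\eta_k=e_k\Big(1+\frac{16}{\delta_kq_k}\Big)+\frac{16\epsilon}{q_k}. \]
The sums $\sum1/(\delta_kq_k)$ and $\sum1/q_k$ are bounded in terms of $h$. Hence $e_k\le c_1\epsilon$, and for
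small $\epsilon$ the conditions $e_k\le1/2$ and $\eta_k\le1$ hold throughout the induction.
\end{proof}

\begin{lemma}\label{lem:nonreal}
For non-real $t\in\Delta_\rho$ there are $W(x,t)$ and $C(t)$, holomorphic in $t$, such that
\begin{gather}
W(x+t,t)\,B(x,t)=C(t)\,W(x,t),\qquad W(0,t)=1,\label{twisted}\\
\|W(\cdot,t)-1\|_h\le c_3\epsilon,\qquad|C(t)-1|\le c_3\epsilon\,|\im t|.\label{twisted_bounds}
\end{gather}
\end{lemma}

\begin{proof}
Put $y=|\im t|$. Since $y<1/4$, we have
\begin{equation}\label{divisor}
|e^{2\pi int}-1|\ge1-e^{-2\pi y}\ge y,\quad n\ne0.
\end{equation}
The non-real points of $\Delta_\rho$ are covered by the open sets $\{|t-t_*|<2y\}$, $t_*\in\Q\cap\Delta_\rho$.
On one such set, take the $Z$ given by Lemma \ref{lem:rational} for $t_*$, and define $F$ by
$Z(x+t)B(x,t)=(1+F(x))Z(x)$. Then $F$ is holomorphic in $t$, and $\|F\|_h\le c_2\epsilon y$ by
\eqref{Cauchy} and \eqref{small}.

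For a function $u$ define $Lu$ and $L^+u$, both with mean zero, by
\[ \widehat{Lu}_n=\frac{\widehat{u}_n}{e^{2\pi int}-1},\qquad
\widehat{L^+u}_n=\frac{\widehat{u}_n}{1-e^{-2\pi int}},\quad n\ne0. \]
Then $(L^+u)(x)=(Lu)(x+t)$ and $L^+u-Lu=u-\widehat{u}_0$. By \eqref{divisor}, both operators have norm
at most $1/y$. The equation $(1+L^+u)(1+F)=(1-\widehat{u}_0)(1+Lu)$ is equivalent to
\[ u=-F-(L^+u)F-\widehat{u}_0\,Lu. \]
For small $\epsilon$, the right-hand side maps the ball $\|u\|_h\le2c_2\epsilon y$ into itself, with Lipschitz
constant at most $5c_2\epsilon$. Its fixed point is a uniform limit of iterates, and so is holomorphic in $t$.
Put $W_1=(1+Lu)Z$. Then
\[ W=W_1(0)^{-1}W_1,\qquad C=W_1(0)^{-1}(1-\widehat{u}_0)W_1(0) \]
satisfy \eqref{twisted} and \eqref{twisted_bounds}.

These local pairs glue together, because \eqref{twisted} and \eqref{twisted_bounds} determine them. Indeed, if
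$(\widetilde{W},\widetilde{C})$ is another pair, then $E=\widetilde{W}W^{-1}$ satisfies
$e^{2\pi int}\widehat{E}_n=\widetilde{C}\widehat{E}_nC^{-1}$. Hence
$|e^{2\pi int}-1|\,|\widehat{E}_n|\le4c_3\epsilon y\,|\widehat{E}_n|$. By \eqref{divisor}, $E$ is constant,
and so $E=E(0)=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
On each half of $\Delta_\rho$ the function $C-1$ is holomorphic, and it tends to $0$ along the real diameter.
By the reflection principle, $C=1$ identically.

Let $t$ tend, through non-real values, to an irrational real number $\alpha\in\Delta_\rho$. The functions $W(\cdot,t)$
form a normal family on $\Omega_h$. Every limit $W_\alpha$ is invertible, and satisfies
$W_\alpha(x+\alpha)B(x,\alpha)=W_\alpha(x)$ and $W_\alpha(0)=1$. The quotient of two such limits has periods $1$ and
$\alpha$, so it equals $1$. Thus, for fixed $x$, the bounded function $W(x,\cdot)$ has equal limits from above and
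from below at almost every real point. By dominated convergence and Morera's theorem it extends
holomorphically to $\Delta_\rho$. Cauchy's formula in $t$ shows that the extension is holomorphic in $(x,t)$.
It stays close to $1$, and $Y=W^{-1}$ is the desired solution.
\end{proof}

\subsection{}\label{subsec:Levi}
We need two facts on meromorphic functions of two variables. Let $\Delta$ be a disc centered at $0$.

\begin{lemma}\label{lem:Levi}
We have the following.
\begin{itemize}
\item[(1)] Let $\Omega\subset\C$ be a disc, and $\Delta'\subset\Delta$ a non-empty open set. Every meromorphic
function on $(\Omega\times\Delta)\cup(\C\times\Delta')$ extends meromorphically to $\C\times\Delta$.
\item[(2)] A meromorphic function $f$ on $\C\times\Delta$ with $f(x+t,t)=f(x,t)$ is independent of $x$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By Hartogs' theorem, the envelope of holomorphy of this domain is $\C\times\Delta$. By Levi's theorem,
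meromorphic functions on a domain in $\C^2$ extend to its envelope of holomorphy; see \cite{KS}.

(2) The function $f(x+u,t)-f(x,t)$ vanishes on the hypersurfaces $u=jt$, $j\in\Z$. They all pass through
the origin, whereas the divisor of a non-zero meromorphic function is locally finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Grothendieck} in Case (ii)]
Assume that the curvature is $1$ at all $U$-periodic points. Shrink $S$ so that it is smooth and $U$ meets
every fiber. On a fiber where $\xi$ is torsion, all but finitely many points are $U$-periodic. Therefore
\begin{equation}\label{torsion}
n\xi(s)=0\quad\Longrightarrow\quad A_n=1\ \text{on}\ X_s.
\end{equation}

We first choose a parameter. Take $s_0$ and $N_0\ge1$ with $N_0\xi(s_0)=0$, and a small holomorphic disc in $S$
passing through $s_0$ and through a generic point. All but countably many points of the disc are generic. Over it,
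write $X_s=\C/(\Z+\Z\tau(s))$, and let $v(s)$ be the logarithm of $N_0\xi(s)$ with $v(s_0)=0$. Since $\xi$ is
not torsion, $v$ is not constant. Hence there is a point $s_1$ with $v(s_1)=a_1/N_1\in\Q$ and $v'(s_1)\ne0$.
Use $t=N_1v-a_1$ as a coordinate on a small disc $\Delta$ around $s_1$, and put $N=N_0N_1$. Then $\varphi$ lifts to
$x\mapsto x+\kappa(t)$, where
\[ N\kappa(t)=t+a+b\,\tau(t),\qquad a,b\in\Z. \]

Regard $A$ and $B:=A_N$ as meromorphic functions on $\C\times\Delta$ with periods $1$ and $\tau(t)$. The singularities
of $B^{\pm1}$ meet the fiber $X_{s_1}$ in a finite set. After shifting $x$ by a constant and shrinking $\Delta$, we may
assume that $B$ is holomorphic and invertible on some $\Omega_h\times\Delta$. Condition \eqref{vanishing} follows from
\eqref{torsion}. Let $Y$ be given by Proposition \ref{prop:local}, and take $\Delta=\Delta_\rho$ with $\rho<h$.

For $\im t>0$ the strips $\Omega_h+jt$, $j\in\Z$, overlap and cover $\C$. Hence \eqref{local_equation} extends $Y$
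meromorphically to $\C\times\{t\in\Delta\mid\im t>0\}$. By Lemma \ref{lem:Levi}(1), $Y$ is meromorphic on
$\C\times\Delta$. It still has period $1$ and satisfies \eqref{local_equation}. Since it is holomorphic and invertible on
$\Omega_h\times\Delta$, each $Y(\cdot,t)$ is an invertible matrix of meromorphic functions.

We have $B(x+\tau,t)=B(x,t)$ and $A(x+t,t)B(x,t)=B(x+\kappa,t)A(x,t)$. It follows that
\[ T=Y(x,t)^{-1}Y(x+\tau,t),\qquad M=Y(x+\kappa,t)^{-1}A(x,t)Y(x,t) \]
are invariant under $x\mapsto x+t$. By Lemma \ref{lem:Levi}(2), they are meromorphic functions of $t$ alone.
We show that both equal $1$. For small real $(\alpha,\beta)\ne(0,0)$, the equation $t=\alpha+\beta\tau(t)$ has a solution
$t(\alpha,\beta)\ne0$, which tends to $0$ with $(\alpha,\beta)$.

At $t=t(0,1/n)$ we have $nt=\tau$, so $Y(x+\tau,t)=B_n(x,t)Y(x,t)=Y(x,t)$ by \eqref{torsion}. These points accumulate
at $0$, whence $T=1$. Thus $Y$ is doubly periodic. Next,
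\[ A_n(x,t)\,Y(x,t)=Y(x+n\kappa,t)\,M^n,\quad n\ge1. \]
Taking $n=N$ gives $M^N=1$. For large $n$ prime to $N$, choose $(\alpha,\beta)\ne(0,0)$ of size $O(1/n)$ so that
$(a+\alpha)/N$ and $(b+\beta)/N$ lie in $\frac1n\Z$. At $t(\alpha,\beta)$ we have $n\xi=0$. There $M^n=1$ by
\eqref{torsion}, and hence $M=1$. These points also accumulate at $0$, so $M=1$ identically.

For every $t\in\Delta$, the matrix $Y(\cdot,t)$ is therefore an invertible solution in elliptic functions. It remains
to choose $t$ generic.
\end{proof}

\section{How homoclinic orbits come in}\label{sec:homoclinic}

In this section we prove Theorem \ref{thm:Chebotarev}. Let $\mathcal{Z}\subset G$ be the Zariski closure of the union of
the curvature classes of the $U$-periodic points. We construct a closed subgroup $G'\subset\mathcal{Z}$, and then show
$G'=G$.

\subsection{}\label{subsec:normal_form}
Here $X$ is $\mathbb{P}^1$ or an elliptic curve. We use the following classical facts \cite{Mi}. The map $\varphi$ has
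infinitely many repelling cycles. They lie in the Julia set $J$, which has no isolated points. If an open set $V'$ meets
$J$, then $\varphi^n(V')\supset J$ for all large $n$.

The forward orbits of the critical points and of the points of $X\setminus U$ contain only finitely many cycles. We can
thus choose a repelling periodic point $o$ such that $\bigcup_n\varphi^{-n}(o)$ lies in $U$ and contains no critical point.
Let $\ell$ be its period and $\lambda$ its multiplier. Let $p:\C\to X$ be the Poincar\'{e} map, which satisfies
\[ p(0)=o,\qquad p'(0)\ne0,\qquad p(\lambda z)=\varphi^\ell(p(z)). \]
Since $|\lambda|>1$ and $\Q$ is divisible, there is a homomorphism $\nu:\C^\times\to\Q$ with $\nu(\lambda)=1$.

\begin{lemma}\label{lem:normal_form}
There exist $m\ge1$, an $m$-th root $\mu$ of $\lambda$, an element $g\in G$ whose eigenvalues lie in $\ker\nu$, and an
invertible matrix $Y(w)$ of meromorphic germs at $0$, with the following property. Writing $[w]=p(w^m)$, we have, for
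small $w\ne0$,
\begin{equation}\label{normal_form}
Y(w)\in\mathcal{P}_{[w]},\qquad A_\ell([w])\,Y(w)=Y(\mu w)\,g.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $A_\ell(p(z))$ is holomorphic and invertible at $0$. By the local theory of Fuchsian $\lambda$-difference
equations \cite{Sa}, there are an invertible meromorphic $Y_0$ and a constant $g_0$ with
$A_\ell(p(z))Y_0(z)=Y_0(\lambda z)g_0$. Choose $m$ so that $m\nu(\alpha)\in\Z$ for every eigenvalue $\alpha$ of $g_0$. Let $E(w)$
act by $w^{m\nu(\alpha)}$ on the generalized $\alpha$-eigenspace. Then $Y(w)=Y_0(w^m)E(w)$ and $g=E(\mu)^{-1}g_0$ satisfy the
equation in \eqref{normal_form}, and the eigenvalues of $g$ lie in $\ker\nu$.

By Chevalley's theorem, $G$ is the stabilizer of a line $\C e$ in a representation of $\GL_r$. Let $y(z)\in\mathcal{P}_{p(z)}$
be a holomorphic section near $0$. By \eqref{invariance}, $A_\ell(p(z))y(z)e=\chi(z)y(\lambda z)e$ for a holomorphic unit $\chi$.
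Put
\[ v(w)=\prod_{k\ge1}\frac{\chi(\lambda^{-k}w^m)}{\chi(0)}\cdot Y(w)^{-1}y(w^m)\,e. \]
Then $gv(w)=\chi(0)v(\mu w)$. So the coefficient of $w^j$ in $v$, if non-zero, is an eigenvector of $g$ with eigenvalue
$\chi(0)\mu^j$. All eigenvalues of $g$ in this representation lie in $\ker\nu$, while $\nu(\mu)\ne0$. Hence only one $j$
occurs, and the line $\C v(w)$ is constant. This means that $Y(w)^{-1}y(w^m)$ stays in one coset $bG$. Replace $Y$ and $g$
with $Yb$ and $b^{-1}gb$. Then \eqref{normal_form} holds, and $g\in G$ by \eqref{invariance}.
\end{proof}

The condition on the eigenvalues allows us to separate $g$ from $\mu$.

\begin{lemma}\label{lem:separation}
Let $F(w,y)$ be a polynomial in the entries of a matrix $y$, whose coefficients are meromorphic germs at $w=0$. If
$F(\mu^{-k},g^k)=0$ for all large $k$, then $F(w,g^j)=0$ for all $j\ge0$.
\end{lemma}

\begin{proof}
We can write $F(w,g^k)=\sum_{\beta,i}P_{\beta,i}(k)\beta^kw^i$. Here $\beta$ runs over a finite subset of $\ker\nu$, the
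$P_{\beta,i}$ are polynomials of bounded degree, and the Laurent series in $w$ converge. The numbers $\beta\mu^{-i}$ are
pairwise distinct. Suppose that some $P_{\beta,i}$ is non-zero, and let $\varrho$ be the largest value of $|\beta\mu^{-i}|$ among
such pairs. In $F(\mu^{-k},g^k)$, the finitely many terms with $|\beta\mu^{-i}|=\varrho$ form a non-zero exponential polynomial.
The other terms sum to $O(\varrho_1^k)$ for some $\varrho_1<\varrho$. So that exponential polynomial is $O(\varrho_1^k)$, too.
This is impossible, since its generating function has a pole of modulus $1/\varrho$.
\end{proof}

\subsection{}\label{subsec:loops}
Fix a small disc $\Delta$ around $w=0$, and put $V=\{[w]\mid w\in\Delta\}$. We assume that $z=w^m$ is a coordinate on $V$,
that $\varphi^j(V)\subset U$ for $0\le j\le\ell$, and that $Y$ is holomorphic and invertible on $\Delta\setminus\{0\}$.

\begin{definition}
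A \emph{loop of length} $n$ is a holomorphic germ $\gamma$ at $0$ with $\gamma(0)\in\Delta\setminus\{0\}$ and
$\varphi^n([\gamma(w)])=[w]$. Its \emph{holonomy} is the meromorphic germ
\[ H_\gamma(w)=Y(w)^{-1}A_n([\gamma(w)])\,Y(\gamma(w)). \]
\end{definition}

By \eqref{invariance}, $H_\gamma(w)\in G$ for small $w\ne0$. Every point of $\varphi^{-n}(o)\cap V$ other than $o$ gives rise to
a loop of length $n$, because $\varphi^n$ is unramified there. Since $V\setminus\{o\}$ meets $J$, loops of every large length
exist.

\begin{proposition}\label{prop:semigroup}
For any $d\ge1$, any loops $\gamma_1,\dots,\gamma_d$, any $j_1,\dots,j_d\ge0$, and all small non-zero $w_1,\dots,w_d$, we have
\[ H_{\gamma_1}(w_1)\,g^{j_1}\cdots H_{\gamma_d}(w_d)\,g^{j_d}\in\mathcal{Z}. \]
\end{proposition}

By the identity theorem, each $w_i$ may then range over a fixed punctured disc on which $H_{\gamma_i}$ is holomorphic and
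invertible.

\begin{proof}
Let $d=1$, and let $\gamma$ have length $n$. Let $\theta$ be the inverse of the germ $w\mapsto w/\gamma(w)$. For large $k$,
the point $u_k=\theta(\mu^{-k})$ satisfies $\mu^ku_k=\gamma(u_k)$. Hence $x_k=[u_k]$ is $U$-periodic, with
$\varphi^{k\ell}(x_k)=[\gamma(u_k)]$ and $\varphi^{n+k\ell}(x_k)=x_k$.

Its exact period is $n+k\ell$ for large $k$. Indeed, the repelling cycle of $o$ has a neighborhood containing no other
periodic orbit, and $x_k$ stays in it for the first $k\ell-O(1)$ steps. If the period were at most $(n+k\ell)/2$, the whole
orbit would lie in this neighborhood. But $x_k$ is close to $o$ and distinct from it.

By \eqref{normal_form}, the curvature class of $x_k$ contains
\[ Y(u_k)^{-1}A_{n+k\ell}(x_k)\,Y(u_k)=H_\gamma(\theta(\mu^{-k}))\,g^k. \]
Apply Lemma \ref{lem:separation} to $P(H_\gamma(\theta(w))y)$, for each polynomial $P$ vanishing on $\mathcal{Z}$. This proves
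the case $d=1$.

For the induction step, let $\gamma$, $\gamma'$ be loops of lengths $n$, $n'$. For large $k$, the germ
$w\mapsto\gamma'(\mu^{-k}\gamma(w))$ is a loop of length $n+k\ell+n'$. By \eqref{normal_form}, its holonomy is
\[ H_\gamma(w)\,g^k\,H_{\gamma'}(\mu^{-k}\gamma(w)), \]
which is defined on a punctured disc independent of $k$. Take $\gamma=\gamma_d$, $\gamma'=\gamma_{d+1}$, and use this loop in the
$d$-th place. The induction hypothesis gives
\[ H_{\gamma_1}(w_1)g^{j_1}\cdots H_{\gamma_d}(w_d)\,g^k\,H_{\gamma_{d+1}}(\mu^{-k}\gamma_d(w_d))\,g^{j_{d+1}}\in\mathcal{Z} \]
for all large $k$. Fix $w_1,\dots,w_d$, and apply Lemma \ref{lem:separation} again. Since $\gamma_d(w_d)\ne0$, we obtain the
assertion for $d+1$.
\end{proof}

The products in the proposition form a semigroup. Its Zariski closure $G'$ is therefore a subgroup of $G$. It is contained
in $\mathcal{Z}$, and contains $g$ and the values of all holonomies.

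\subsection{}\label{subsec:algebraization}
Choose a representation $\mathcal{V}$ of $\GL_r$ and a line $L\subset\mathcal{V}$ whose stabilizer is $G'$. For every loop
$\gamma$ of length $n$, we have $A_n([\gamma(w)])Y(\gamma(w))L=Y(w)L$. If $\zeta^m=1$, then $\zeta\gamma$ is also a loop of length $n$.
Comparing the two, we get $Y(\zeta w)L=Y(w)L$ on an open set, and hence everywhere. So $f([w])=Y(w)L$ defines a
holomorphic map $f:V\to\mathbb{P}(\mathcal{V})$. It satisfies
\begin{equation}\label{equivariance}
A_n(x)f(x)=f(\varphi^n(x))
\end{equation}
near every point of $\varphi^{-n}(o)\cap V$. At $o$ itself this holds because $g\in G'$.

\begin{lemma}\label{lem:algebraization}
The map $f$ extends to a morphism $X\to\mathbb{P}(\mathcal{V})$ such that $Af=f\circ\varphi$.
\end{lemma}

\begin{proof}
The equation $F(\lambda z)=A_\ell(p(z))F(z)$ extends the germ $F=f\circ p$ to a holomorphic map $\C\to\mathbb{P}(\mathcal{V})$. Let
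$p(z_0)=o$. For large $k$, apply \eqref{equivariance} with $n=k\ell$ at $p(\lambda^{-k}z_0)$. We find that $p$ is unramified at
$z_0$, and that $F=f\circ p$ near $z_0$. More generally, let $p(z_0)=a\in\varphi^{-j\ell}(o)$. The same applied to $\lambda^jz_0$
shows that $p$ is unramified at $z_0$, and that the germ $F\circ p^{-1}$ at $a$ equals $A_{j\ell}^{-1}\cdot(f\circ\varphi^{j\ell})$.
This germ does not depend on $z_0$.

Let $\Sigma$ be the Riemann surface of all germs, possibly ramified, of $F\circ p^{-1}$ that arise from points of $\C$. Both $p$
and $F$ factor through the surjection $\C\to\Sigma$; let $\pi:\Sigma\to X$ be induced by $p$. As an image of $\C$, the surface
$\Sigma$ is not hyperbolic. It is therefore a compact Riemann surface $\overline{\Sigma}$ with at most two points removed.

We have shown that each point of the infinite set $\bigcup_j\varphi^{-j\ell}(o)$ has at most one preimage under $\pi$, counted
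with multiplicity. In particular, $\pi$ omits three values near each puncture. By Picard's theorem it extends to
$\overline{\Sigma}$, and the extension has degree one. Hence $f$ extends holomorphically to $X$ minus the images of the
punctures. These images are the values omitted by $p$, and they form a finite set $E$.

It remains to treat the points of $E$. We have $\varphi^{-\ell}(E)\subset E$. So each $e\in E$ is a totally ramified fixed point of
$\psi=\varphi^{2\ell}$, and in a B\"{o}ttcher coordinate $\psi(x)=x^{d}$ with $d\ge2$. By analytic continuation,
$A_{2\ell}f=f\circ\psi$ on $X\setminus E$. We apply Lemma \ref{lem:puncture} below, and conclude that $f$ extends to $e$.

Thus $f$ is a morphism on $X$, and \eqref{equivariance} holds identically whenever a loop of length $n$ exists. Comparing two
consecutive large values of $n$ gives $Af=f\circ\varphi$.
\end{proof}

\begin{lemma}\label{lem:puncture}
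The map $f$ extends holomorphically to each $e\in E$.
\end{lemma}

\begin{proof}
Here $X=\mathbb{P}^1$, since $E\ne\emptyset$. We compare Nevanlinna characteristics on $\C$. Put $d_0=\deg\varphi^\ell$. The
functional equations of $p$ and $F$ give
\[ T(|\lambda|R,p)=d_0T(R,p)+O(1),\qquad T(|\lambda|R,F)\le T(R,F)+O(T(R,p)). \]
Summing along geometric progressions of radii, we obtain $T(R,F)=O(T(R,p))$.

Let $u$ be a quotient of two homogeneous coordinates of $f$ which is holomorphic at $o$. Then $u\circ p$ is meromorphic on
$\C$, and $T(R,u\circ p)\le c\,T(R,p)$ for some constant $c$ and all large $R$. Take a coordinate $x$ on $X$ with $x(o)=0$ and
$x(e)=\infty$, so that $p$ is entire. The zeros of $p(\lambda^jz)$ are the points where $p$ takes one of the $d_0^j$ values in
$\varphi^{-j\ell}(o)$. Fix $j$ with $d_0^j\ge16$. By the second main theorem, there are arbitrarily large $R$ with
\[ N(R,1/p)\ge\tfrac34\,T(R,p). \]
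For any $n$ there are polynomials $P$, $Q$ of degree at most $n$, with $Q\ne0$, such that $Qu-P$ vanishes to order at least
$2n$ at $o$. Then $(Qu-P)\circ p$ vanishes to this order at every zero of $p$. Its characteristic is at most
$(n+c)T(R,p)+O(1)$, since $|Qu-P|=O(\max(1,|x|)^n\max(1,|u|))$ and its poles are among those of $u\circ p$. If it is not
identically zero, the first main theorem gives $\frac32n\le n+c$. For $n>2c$ we conclude that $u=P/Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Chebotarev}]
The set $\{(x,y)\in\mathcal{P}\mid yL=f(x)\}$ is algebraic, by Lemma \ref{lem:algebraization}. It dominates $X$, since it contains the
points $([w],Y(w))$. It is stable under $(x,y)\mapsto(\varphi(x),A(x)y)$. Its ideal in $R$ is thus proper and $\sigma$-stable, and
hence zero. It follows that $G$ stabilizes $L$, so $G=G'\subset\mathcal{Z}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Grothendieck} in Case (iii)]
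Apply Theorem \ref{thm:Chebotarev} on $X_s$, for a generic $s$. The Galois group is trivial, and by (P2) so is the equation
on $X_s$.
\end{proof}

\section{Consequences, and limits of generalization}\label{sec:conclusion}

\subsection{}
The passage from Theorem \ref{thm:Grothendieck} to Theorem \ref{thm:Katz} follows the pattern of Katz \cite{Ka}.

\begin{proof}[Proof of Theorem \ref{thm:Katz}]
The subgroups that contain the curvatures are closed under finite intersections. So there is a smallest one,
$\mathbf{H}\subset\mathbf{G}$. At a point of period $n$ we have $A_n(x)=A(x)^{-1}A_n(\varphi(x))A(x)$. Hence
$A^{-1}(\varphi^*\mathbf{H})A$ contains the curvatures, and so includes $\mathbf{H}$. The two groups have the same dimension and
the same number of geometric components, so they are equal.

It follows that the ideal of $Y^{-1}\mathbf{H}_RY$ in $R\otimes_{\Bbbk}\Bbbk[G]$ is $\sigma$-stable. By (P3),
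$Y^{-1}\mathbf{H}_RY=H_R$ for a closed subgroup $H\subset G$. Applying the automorphisms $Y\mapsto Yg$, we see that $H$ is normal.

Let $\varrho$ be a representation of $G$ with kernel $H$. By (P2) and Hilbert's Theorem 90, there is an invertible matrix $Y'$
over $R$ with $g(Y')=Y'\varrho(g)$. Then $A'=\sigma(Y')Y'^{-1}$ has entries in $K$. For almost all periodic $x$, of period $n$, and
for $y\in\mathcal{P}_x$, we have
\[ A'_n(x)\,Y'(x,y)=Y'(x,A_n(x)y)=Y'(x,y)\,\varrho(y^{-1}A_n(x)y)=Y'(x,y). \]
By Theorem \ref{thm:Grothendieck}, the equation defined by $A'$ is trivial. Since $R^\sigma=\Bbbk$, the matrix $Y'$ has entries in
$K$. Therefore $\varrho$ is trivial, $H=G$, and $\mathbf{H}=\mathbf{G}$.
\end{proof}

\begin{corollary}\label{cor:mod_p}
Assume that the periodic points are Zariski dense in $X$, and that all data are defined over a number field. Extend them to a
model of finite type over $\Z$, and let $\mathcal{U}$ be a non-empty open subset of this model on which $A^{\pm1}$ are regular. If
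the curvature is $1$ at every $\mathcal{U}$-periodic point with values in a finite field, then \eqref{equation} is trivial.
\end{corollary}

\begin{proof}
The points fixed by $\varphi^n$ whose orbits lie in $\mathcal{U}$ form a scheme of finite type over $\Z$. The matrix $A_n-1$ vanishes
at its closed points, and hence at all of its points. Theorem \ref{thm:Grothendieck} applies.
\end{proof}

A non-torsion section of an elliptic scheme has Zariski dense torsion values unless the curve and the section both become
constant on a finite cover; see \cite[Chapter 3]{Z}. So, over finitely generated fields of characteristic zero, the corollary
leaves out only those automorphisms which can be defined over $\overline{\Q}$. These are the shift, for which the statement is
false \cite{PS}; the dilations by algebraic numbers, treated in \cite{D}; and the translations by algebraic points of elliptic
curves. Our method needs a varying step and does not reach the last case.

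\subsection{}
Finally, we show that the hypotheses cannot be relaxed in two natural directions.

\begin{example}
Let $\varphi(s,x)=(s,s^2x)$ and $A=(1-sx)/(1-x)$. The orders of $A$ at the points $x=s^{2j}$, $j\in\Z$, sum to $-1$, whereas those of
any $\sigma(c)/c$ sum to $0$. So the equation is not trivial. If $s^2$ has order $n$, then $A_n=(1-s^nx^n)/(1-x^n)$, which equals $1$
when $s^n=1$. Thus in Theorem \ref{thm:Grothendieck}, ``almost all'' cannot be replaced with ``a Zariski dense set of.''

Now add a variable $y$, and consider the family of birational maps of surfaces
\[ \varphi(s,x,y)=\Big(s,\ s^2x,\ y+\frac{x}{1-x}-\frac{sx}{1-sx}\Big). \]
If $s^2$ has order $n$, then $\varphi^n$ fixes $x$ and adds to $y$ the quantity
\[ \frac{nx^n}{1-x^n}-\frac{ns^nx^n}{1-s^nx^n}. \]
For $x\ne0$ this vanishes exactly when $s^n=1$. So the periodic points are Zariski dense, and the same $A$ has curvature $1$ at
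almost all of them. Yet the equation is not trivial, since the leading coefficient at $y=\infty$ of a solution would be a solution
in $\C(s,x)$. Hence Theorem \ref{thm:Grothendieck} fails for rational self-maps of families of surfaces.
\end{example}

\end{document}
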